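\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\wS}{\widetilde{S}}

\title{Complexity theorems for group algebras of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a finite group and $\omega$ the exponent of matrix multiplication. We determine the arithmetic complexity of convolution on $G$ up to a factor $|G|^{\varepsilon}$: it is $\sum_\chi\chi(1)^\omega$, where $\chi$ runs over the irreducible characters. We also prove that every finite group has a Fourier transform computable in $O(|G|^{\kappa+\varepsilon})$ operations, where $\kappa=\frac37\,\omega(1,1,\frac43)$. Current bounds for rectangular matrix multiplication give $\kappa\le 121/112<1.081$, while the best previous exponent for all finite groups is $\omega/2\le 9/8$. The proofs combine the Mackey machine with a reduction along double cosets, and they use the classification of finite simple groups.
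\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a finite group. After a basis is chosen in each irreducible representation $\rho$, the Wedderburn decomposition becomes an explicit linear map
\[
F:\C G\longrightarrow\bigoplus_{\rho}\Mat_{d_\rho}(\C),\qquad f\longmapsto(\rho(f))_\rho,
\]
called a {\em Fourier transform} of $G$. Two computational problems are attached to it. The first is to evaluate $F$, for a choice of bases that we are free to make. The second is to multiply two elements of $\C G$, that is, to convolve two functions on $G$. In both problems one counts arithmetic operations over $\C$, and constants that depend only on $G$ are free.

Fast Fourier transforms on general groups go back to Beth \cite{beth}, Clausen \cite{clausen}, and Diaconis--Rockmore \cite{dr}. Algorithms with $|G|(\log|G|)^{O(1)}$ operations are known for supersolvable groups \cite{baum} and symmetric groups \cite{clausen}. Quasi-linear algorithms for solvable groups and for $SL_2(\mathbb F_q)$ appear in the recent preprint \cite{ql}. Maslen and Rockmore \cite{mr} conjecture that such algorithms exist for every finite group.

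The best general result is due to Umans \cite{umans}, following Hsu--Umans \cite{hu}. It solves both problems in $O(|G|^{\omega/2+\varepsilon})$ operations. This is the cost of multiplying two square matrices with $|G|$ entries each. Two questions remain. What is the true cost of convolution on a given group, which may have no representation of degree close to $|G|^{1/2}$? And how far below $\omega/2$ can the exponent of the Fourier transform be pushed? In this paper we answer the first question completely and make progress on the second.

\subsection{Convolution}
Let $\mu(G)$ be the least size of an arithmetic circuit that computes the coefficients of $ff'$ from those of $f,f'\in\C G$. It is well known that the {\em tensor rank} of this bilinear map is governed by $\sum_\chi\chi(1)^\omega$; this is a starting point of the work of Cohn and Umans \cite{cu}. Tensor rank ignores additions and scalar multiplications, so it ignores the cost of the Fourier transforms. Our first result says that this cost never dominates.

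\begin{theorem}[=Theorem \ref{thm:conv}]\label{intro:conv}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for every finite group $G$,
\[
\frac12\sum_{\chi\in\Irr(G)}\chi(1)^\omega\ \le\ \mu(G)\ \le\ C_\varepsilon|G|^\varepsilon\sum_{\chi\in\Irr(G)}\chi(1)^\omega .
\]
\end{theorem}

For example, convolution on $GL_3(\mathbb F_q)$ has complexity $q^{3+3\omega+o(1)}$, whereas the bound of \cite{umans} is $q^{9\omega/2+o(1)}$.

\subsection{The exponent of the Fourier transform}
Let $\omega(1,1,k)$ be the exponent of multiplying an $n\times n$ matrix by an $n\times n^k$ matrix, and put
\[
\kappa:=\tfrac37\,\omega(1,1,\tfrac43).
\]

\begin{theorem}[=Theorem \ref{thm:dft}]\label{intro:dft}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Every finite group $G$ has a Fourier transform $F$ such that $F$ and $F^{-1}$ can be computed in at most $C_\varepsilon|G|^{\kappa+\varepsilon}$ operations.
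\end{theorem}

Since $\omega(1,1,\frac43)\le\omega+\frac13$, we have $\kappa<\omega/2$ unless $\omega=2$. The bounds $\omega<2.372$ and $\omega(1,1,\frac32)<2.795$ of \cite{vxxz} give, by convexity, $\kappa<1.138$ in place of $\omega/2<1.186$. The recent bound $\omega\le 9/4$ of \cite{openai} was extended by Uzna\'nski \cite{uz} to
\[
\omega(1,1,k)\le 1+k+\frac1{4k}\qquad(k\ge\tfrac12).
\]
With these bounds Umans' exponent is $9/8=1.125$, and ours is
\[
\kappa\le\frac{121}{112}<1.081 .
\]
None of these numerical bounds is used in the proofs.

\subsection{Methods}
We arrange the computation so that each dense matrix in it is applied to many vectors. Rectangular matrix multiplication then handles all these vectors together. Two reductions make this possible.

The first is the Mackey machine, or Clifford theory \cite{clifford}, for a minimal normal subgroup. We use it in the form of an explicit isomorphism with matrices over a twisted groupoid algebra, as formulated by Tang and Tseng \cite[Sec.~3]{tt}. It factors a Fourier transform of $G$ into cheap maps and copies of a small number of standard maps attached to simple groups. For solvable groups no standard maps occur, and we recover a quasi-linear bound as in \cite{ql}.

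The second reduction decomposes $\C G$ as a bimodule over a subgroup $H$. It passes through an inverse Fourier transform on each intersection $H\cap x^{-1}Hx$. This device comes from the triple subgroup reduction of Umans \cite{umans}; here the intersections need not be normal. The number of distinct entries in the dense matrices that remain is computed from the permutation character of $G$ on $G/H$.

\subsection{Outlook}
Theorem \ref{intro:dft} falls short of the conjecture of Maslen and Rockmore. It gives exponent one only if $\omega(1,1,\frac43)=\frac73$. The fraction $3/7$ comes from the root system $G_2$. For instance, a Ree group of order about $q^7$ has no proper subgroup of index less than $q^3$. These groups are therefore the first test case for any further improvement.

\subsection{Structure of the paper}
Sec.~\ref{sec:prelim} fixes the model of computation and lists the facts that we quote. The two reductions are carried out in Sec.~\ref{sec:mackey} and Sec.~\ref{sec:double}. Simple groups are treated in Sec.~\ref{sec:simple}, and the two theorems are proved in Sec.~\ref{sec:general}.

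\section{Preliminary material}\label{sec:prelim}

We write $h(G)$ for the number of conjugacy classes of $G$, $b(G)$ for its largest irreducible character degree, and $\id_m$ for the identity matrix of size $m$. A {\em simple section} always means a nonabelian simple quotient of a subgroup.

Throughout, $N$ denotes an upper bound for the order of the group under discussion. We write $X\lesssim Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$, where $C_\varepsilon$ depends only on $\varepsilon$ and on the parameter $k$ introduced below. We write $X\approx Y$ if $X\lesssim Y\lesssim X$.

\subsection{Linear circuits}
A linear circuit is a sequence of operations $(u,v)\mapsto\lambda u+\lambda'v$ with constants $\lambda,\lambda'\in\C$. Let $L(M)$ be the least size of a linear circuit that computes the matrix $M$. Permuting and copying coordinates is free, so a monomial matrix of size $n$ costs at most $n$.

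We use two standard facts; see \cite[Ch.~13]{bcs}. The Fourier transform of an abelian group of order $n$ costs $O(n\log n)$. For an $n\times n$ matrix $M$ we have the transposition principle $L(M^t)=O(L(M)+n)$.

Fix a real number $k\ge1$, and put
\[
\delta:=\omega(1,1,k)-k-1\ge0 .
\]
In the end we take $k=1$ or $k=4/3$.

\begin{lemma}\label{lem:block}
Let $M_j$ be square matrices of sizes $n_j\le n\le N$, and let $m_j$ be positive integers. Then
\[
L\Big(\bigoplus_jM_j\otimes\id_{m_j}\Big)\lesssim n^{\delta}\Big(\sum_jn_jm_j+n^{k-1}\sum_jn_j^2\Big).
\]
\end{lemma}
\begin{proof}
Take a fast bilinear algorithm for multiplying an $n_j\times n_j$ matrix by an $n_j\times\lceil n_j^k\rceil$ matrix, and fix its first argument to be $M_j$. This gives a linear circuit of size $\lesssim n_j^{1+k+\delta}$. At most $m_j/n_j^k+1$ copies of this circuit compute $M_j\otimes\id_{m_j}$. Now sum over $j$.
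\end{proof}

\subsection{Skew Fourier transforms}
It is convenient to allow unrelated bases for the rows and the columns.

\begin{definition}
A {\em skew Fourier transform} of $G$ is a map $f\mapsto(A_\rho\,\rho(f)B_\rho)_\rho$, where the $A_\rho$ and $B_\rho$ are invertible matrices. We denote by $T(G,m)$ the maximum of $L(F\otimes\id_m)$ over all skew Fourier transforms $F$ of $G$.
\end{definition}

The inverse of this map sends $(X_\rho)_\rho$ to the function
\[
g\longmapsto\sum_\rho\frac{d_\rho}{|G|}\operatorname{tr}\big(X_\rho B_\rho^{-1}\rho(g^{-1})A_\rho^{-1}\big).
\]
Up to monomial matrices, this is the transpose of a skew Fourier transform. So $m$ copies of the inverse cost $O(T(G,m)+m|G|)$. For a Fourier transform $F$ itself, the same formula gives
\begin{equation}\label{eq:inverse}
L(F^{-1})=O(L(F)+|G|).
\end{equation}

Multiplying $m$ elements of $\bigoplus_\rho\Mat_{d_\rho}(\C)$, on the left or on the right, by one fixed element is a map as in Lemma \ref{lem:block}, with $n_\rho=d_\rho$ and $m_\rho=md_\rho$. Its cost is
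\begin{equation}\label{eq:dense}
\lesssim b(G)^\delta\,|G|\,\big(m+b(G)^{k-1}\big).
\end{equation}
In particular, this bounds the cost of passing from $m$ copies of one skew Fourier transform to $m$ copies of another.

\subsection{Finite simple groups}\label{subsec:facts}
Let $S$ be a nonabelian finite simple group, and let $\wS$ be its Schur cover. In this subsection $N=|S|$. By the classification, $|\Out(S)|\approx1$ and $|\wS|\approx|S|$; see \cite{gls}. There are at most two simple groups of any given order \cite{klst}.

With finitely many exceptions, $S$ is alternating or of Lie type, and in the second case $\wS$ is the group of fixed points of a Steinberg endomorphism of a simply connected simple algebraic group. Let $r$ be the rank of the algebraic group, $u$ its number of positive roots, and $D=2u+r$ its dimension. Let $q$ be the absolute value of the eigenvalues of the endomorphism on the character lattice. For Suzuki and Ree groups, $q$ is the square root of the size of the field. We use the following facts.
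\begin{enumerate}
\item[(F1)] $|S|\approx q^D$. If $P<S$ comes from a stable parabolic subgroup whose unipotent radical has dimension $i$, then $|S:P|\approx q^i$. The number of double cosets of $P$ is at most the order of the Weyl group, which is $\approx1$. See \cite{gls}.
\item[(F2)] $h(\wS)\lesssim q^r$; see \cite{fg}.
\item[(F3)] $b(\wS)\lesssim q^u$; see \cite{lmt}.
\item[(F4)] Apart from the groups $PSL_2(q)$ and finitely many others, a nonidentity element of $S$ fixes a proportion at most $4/(3q)$ of the points in any nontrivial transitive action. This is proved in \cite{ls} for primitive actions, and the general case follows by passing to a primitive quotient.
\end{enumerate}

Put $\beta(S):=q^u$ for these groups of Lie type, and $\beta(S):=|S|^{1/2}$ for all other $S$. Since $h(A_n)\le2^n\approx1$, in all cases we have
\begin{equation}\label{eq:beta}
b(\wS)\lesssim\beta(S),\qquad\beta(S)^2\lesssim|S|/h(S).
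\end{equation}

\section{Group extensions and the Mackey machine}\label{sec:mackey}

In this section we reduce Fourier transforms to simple groups. The induction requires twisted group algebras. For a normalized $2$-cocycle $\alpha$ on $G$ with values in $\C^\times$, let $\C^\alpha G$ be the algebra with basis $u_g$ and product $u_gu_{g'}=\alpha(g,g')u_{gg'}$. A Fourier transform of $\C^\alpha G$ is an algebra isomorphism onto a direct sum of matrix algebras, written in the basis $u_g$ and the basis of matrix units.

\subsection{The twisted groupoid algebra}
Let $M$ be a normal subgroup of $G$ and $Q=G/M$. Let $B=\C^\alpha M$, and fix a set $\widehat B$ of matrix representations containing one from each class of irreducible representations of $B$.

Choose a representative $t_x\in G$ of each $x\in Q$, and put $v_x=u_{t_x}$. Each $f\in\C^\alpha G$ is uniquely a sum $\sum_xf_xv_x$ with $f_x\in B$. The map $f\mapsto(f_x)_x$ is monomial. The group $Q$ acts on $\widehat B$ from the right, and there are invertible matrices $T_{\theta,x}$ such that
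\begin{equation}\label{eq:intertwiner}
\theta(v_xyv_x^{-1})=T_{\theta,x}\,\theta^x(y)\,T_{\theta,x}^{-1}\qquad(y\in B).
\end{equation}
Define a linear isomorphism
\[
\Psi_x:B\longrightarrow\bigoplus_{\theta\in\widehat B}\Mat_{d_\theta}(\C),\qquad y\longmapsto(\theta(y)T_{\theta,x})_\theta .
\]
The next statement is Clifford theory in coordinates; compare \cite[Sec.~3]{tt}.

\begin{proposition}\label{prop:mackey}
The map $f\mapsto(\Psi_x(f_x))_{x\in Q}$, followed by a monomial map, is an algebra isomorphism
\[
\C^\alpha G\longrightarrow\bigoplus_{O}\Mat_{d_O|O|}(\C)\otimes\C^{c_O}Q_O .
\]
Here $O$ runs over the $Q$-orbits in $\widehat B$, $d_O$ is the degree of the members of $O$, $Q_O$ is the stabilizer of one member, and $c_O$ is a $2$-cocycle on $Q_O$.
\end{proposition}
\begin{proof}
Write $v_xv_{x'}=\tau(x,x')v_{xx'}$ with $\tau(x,x')\in B^\times$. By \eqref{eq:intertwiner} and Schur's lemma, there are scalars $c^\theta(x,x')$ with
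\[
\theta(\tau(x,x'))\,T_{\theta,xx'}=c^\theta(x,x')\,T_{\theta,x}T_{\theta^x,x'} .
\]
Since $(yv_x)(y'v_{x'})=y(v_xy'v_x^{-1})\tau(x,x')v_{xx'}$, the $(\theta,xx')$-component of the image of this product is
\[
c^\theta(x,x')\cdot\big(\theta(y)T_{\theta,x}\big)\cdot\big(\theta^x(y')T_{\theta^x,x'}\big).
\]
By associativity, $c$ is a $2$-cocycle on the action groupoid $\widehat B\rtimes Q$. So our map is an algebra isomorphism onto $\bigoplus_O\Mat_{d_O}(\C)\otimes\C^c[O\rtimes Q]$, where $\C^c[O\rtimes Q]$ is the twisted groupoid algebra.

Fix a base point of $O$. For each $\theta\in O$, let $w_\theta$ be the basis element of an arrow from the base point to $\theta$. Then $e_{\theta\theta'}\otimes z\mapsto w_\theta^{-1}zw_{\theta'}$ is a monomial algebra isomorphism from $\Mat_{|O|}(\C)\otimes\C^{c_O}Q_O$ to $\C^c[O\rtimes Q]$.
\end{proof}

\subsection{Minimal normal subgroups}
We now take $M$ to be a minimal normal subgroup and compute the maps $\Psi_x$.

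\begin{lemma}\label{lem:abelian}
If $M$ is abelian, then $\widehat B$ can be chosen so that $L(\Psi_x)=O(|M|\log|M|)$ for all $x$.
\end{lemma}
\begin{proof}
The group $M$ is an elementary abelian $p$-group. Commutators of the basis elements of $B$ define a $G$-invariant alternating form on $M$. Its radical is normal in $G$, so the form is zero or nondegenerate.

If the form is zero, then $B=\C M$ after rescaling the basis. Hence $\Psi_x$ is an abelian Fourier transform up to diagonal matrices.

Suppose that the form is nondegenerate, and let $|M|=p^{2n}=d^2$. A symplectic basis of $M$ gives, after rescaling, generators $X_i,Z_i$ of $B$ for $1\le i\le n$. They satisfy $X_i^p=Z_i^p=1$ and $Z_iX_i=\zeta X_iZ_i$ for a primitive $p$-th root of unity $\zeta$, and all other pairs commute. The unique irreducible representation $\theta$ acts on $(\C^p)^{\otimes n}$, with the $X_i$ acting as cyclic shifts and the $Z_i$ acting diagonally. The map
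\[
\sum_{a,a'\in\mathbb F_p^n}y(a,a')X^aZ^{a'}\longmapsto\theta(y)
\]
consists of $d$ abelian Fourier transforms of size $d$, one for each $a$.

Let $\Lambda<M$ be the Lagrangian subspace belonging to the $Z_i$. By \eqref{eq:intertwiner}, the columns of $T_{\theta,x}$ form a joint eigenbasis for the Lagrangian $\Lambda'=t_x\Lambda t_x^{-1}$. The joint eigenbasis of a Lagrangian is unique up to order and scaling. There is a symplectic basis $e_i,e_i'$ of $M$ with
\[
\Lambda=\langle e_1,\dots,e_n\rangle,\qquad\Lambda'=\langle e_1',\dots,e_j',e_{j+1},\dots,e_n\rangle
\]
for some $j$. Computing in the model of $\theta$ attached to this basis, we see that, up to monomial matrices, $T_{\theta,x}$ is the Fourier transform of $\mathbb F_p^j$ tensored with an identity matrix. So multiplying the $d$ rows of $\theta(y)$ by $T_{\theta,x}$ costs $O(d^2\log d)$.
\end{proof}

For each nonabelian simple group $S$, we fix once and for all cocycles $\gamma$ representing the elements of $H^2(S,\C^\times)$, irreducible matrix representations of each $\C^\gamma S$, and automorphisms $a$ representing the elements of $\Out(S)$.

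Given $(\gamma,a)$, there is a unique representative $\gamma'$ for which some algebra isomorphism $\phi:\C^{\gamma'}S\to\C^\gamma S$ sends each $u_s$ to a multiple of $u_{a(s)}$. Since $S$ is perfect, $\phi$ is unique too. For each of the fixed representations $\theta$ of $\C^\gamma S$, we fix a matrix $T_{\theta,a}$ such that $T_{\theta,a}^{-1}(\theta\circ\phi)T_{\theta,a}$ is one of the fixed representations of $\C^{\gamma'}S$.

\begin{definition}
The {\em standard maps} of $S$ are the $|S|\times|S|$ matrices
\[
\Phi_{\gamma,a}:y\longmapsto(\theta(y)T_{\theta,a})_\theta\qquad(y\in\C^\gamma S).
\]
\end{definition}

\begin{lemma}\label{lem:nonabelian}
If $M\cong S^l$ with $S$ nonabelian simple, then the choices can be made so that each $\Psi_x$ is, up to monomial matrices, a tensor product of $l$ standard maps of $S$.
\end{lemma}
\begin{proof}
The subalgebras of $B$ spanned by two different simple factors commute, because the commutator pairing between the factors is a bicharacter on perfect groups. After rescaling the basis, $B=\bigotimes_{i=1}^l\C^{\gamma_i}S$, where the $\gamma_i$ are among the fixed representatives. Let $\widehat B$ consist of the tensor products of the fixed representations.

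Conjugation by $t_x$ carries some factor of $M$ onto the $i$-th factor by an automorphism $a_i$ of $S$. Multiplying $t_x$ by an element of $M$ changes the $a_i$ by arbitrary inner automorphisms. So we may assume that each $a_i$ is one of the fixed representatives. For $\theta=\bigotimes_i\theta_i$ we can then take $T_{\theta,x}$ to be $\bigotimes_iT_{\theta_i,a_i}$ times a permutation of the tensor factors. Thus $\Psi_x$ is $\bigotimes_i\Phi_{\gamma_i,a_i}$ followed by a permutation of coordinates.
\end{proof}

\subsection{Factorization into layers}
Fix a group $G$ and a sufficiently large absolute constant $C$. We call a square matrix a {\em layer} if, after permuting rows and columns, it is the direct sum of some standard maps of simple sections of $G$ and of one matrix, of some size $n\ge0$, that costs at most $Cn\log(2|G|)$. A direct sum of layers is a layer.

\begin{theorem}\label{thm:layers}
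The group $G$ has a Fourier transform that is a product of $O(\log 2|G|)$ layers. In particular, if $G$ is solvable, this transform costs $O(|G|\log^22|G|)$.
\end{theorem}
\begin{proof}
We show by induction that, for every section $K$ of $G$ and every cocycle $\alpha$, the algebra $\C^\alpha K$ has a Fourier transform that is a product of at most $C'\log|K|$ layers, for an absolute constant $C'$. The trivial group needs none.

Let $M$ be a minimal normal subgroup of $K$. A tensor product of $l$ standard maps is a product of $l$ layers, one for each tensor factor. So by Lemmas \ref{lem:abelian} and \ref{lem:nonabelian}, the isomorphism of Proposition \ref{prop:mackey} is a product of $O(\log|M|)$ layers.

It remains to apply a direct sum of Fourier transforms of the algebras $\C^{c_O}Q_O$. Each $Q_O$ is a section of $G$ of order at most $|K|/|M|$. We apply the inductive hypothesis to each of them, pad the factorizations with identity matrices to a common length, and take direct sums.
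\end{proof}

\section{Double cosets}\label{sec:double}

Let $H$ be a subgroup of $G$. We view $\C G$ as a module over $H\times H$, and put
\[
E(G,H):=\dim\End_{H\times H}(\C G).
\]

\begin{lemma}\label{lem:E}
Let $\pi$ be the permutation character of $G$ on $G/H$. Then $E(G,H)=\sum_{\mathcal K}\pi(\mathcal K)^2$, where $\mathcal K$ runs over the conjugacy classes of $G$.
\end{lemma}
\begin{proof}
The character of $\C G$ at $(g,g')\in H\times H$ is $|C_G(g)|$ if $g$ and $g'$ are conjugate in $G$, and is zero otherwise. Its squared norm is therefore
\[
\frac1{|H|^2}\sum_{\mathcal K}|\mathcal K\cap H|^2\frac{|G|^2}{|\mathcal K|^2}=\sum_{\mathcal K}\pi(\mathcal K)^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:double}
Let $I=|G:H|$ and $\nu=|H\backslash G/H|$. There is a Fourier transform $F$ of $G$ such that, for all $m\ge1$,
\[
L(F\otimes\id_m)\lesssim\nu\Big(m|G|+\max_{J\le H}T\big(J,m|G:J|\big)\Big)+I^\delta\Big(m|G|+I^{k-1}E(G,H)\Big).
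\]
\end{proposition}
\begin{proof}
Fix the irreducible modules $V_\sigma$ of $H$, with bases. We divide the proof into two steps.

\smallskip
\noindent{\bf Step 1.} We decompose one double coset $HxH$. Put $J=H\cap x^{-1}Hx$ and $e=|H:J|$. The map $g\otimes g'\mapsto gxg'$ identifies the bimodule $\C[HxH]$ with $\C H\otimes_{\C J}\C H$, where $J$ acts on the right of the first factor through $j\mapsto xjx^{-1}$. If $y_1,\dots,y_e$ represent the cosets $J\backslash H$, then the elements $g\otimes y_i$ form the natural basis.

Fix the irreducible modules $W_\rho$ of $J$, with bases, and let $F_J$ be the resulting Fourier transform. Decomposing each right $J$-module $V_\sigma^*$ into copies of the $W_\rho^*$ gives a skew Fourier transform of $H$,
\[
F':\C H\longrightarrow\bigoplus_\rho U_\rho\otimes W_\rho^* .
\]
It is a map of $(H,J)$-bimodules, and each $U_\rho$ is, in its basis, a direct sum of modules $V_\sigma$. Since $\C H$ is free of rank $e$ over $\C J$, we have $\dim U_\rho=e\dim W_\rho$. In the same way, decomposing each left $J$-module $V_\tau$ gives a skew Fourier transform
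\[
F'':\C H\longrightarrow\bigoplus_\rho W_\rho\otimes U'_\rho .
\]
It is a map of $(J,H)$-bimodules, and each $U'_\rho$ is a direct sum of modules $V_\tau^*$.

Put $R_\rho=W_\rho^*\otimes_{\C J}\C H$, with the basis given by the $y_i$. Applying $F_J$ on each coset $Jy_i$ identifies $\C H$ with $\bigoplus_\rho W_\rho\otimes R_\rho$ as a $(J,H)$-bimodule. By Schur's lemma,
\begin{equation}\label{eq:theta}
F''\circ(F_J\otimes\id_e)^{-1}=\bigoplus_\rho\id_{W_\rho}\otimes\Theta_\rho
\end{equation}
for some isomorphisms $\Theta_\rho:R_\rho\to U'_\rho$ of right $H$-modules. Now consider the isomorphisms of $(H,H)$-bimodules
\[
\C H\otimes_{\C J}\C H\xrightarrow{\ F'\otimes\id_e\ }\bigoplus_\rho U_\rho\otimes R_\rho\xrightarrow{\ \bigoplus_\rho\id_{U_\rho}\otimes\Theta_\rho\ }\bigoplus_\rho U_\rho\otimes U'_\rho .
\]
Because $\dim U_\rho=e\dim W_\rho$ for every $\rho$, the matrix of the second arrow is a direct sum of $e$ copies of \eqref{eq:theta}, up to permutations of coordinates. So the composite uses $e$ copies each of $F'$ and $F''$, and $e^2$ copies of $F_J^{-1}$. As $e|H|=e^2|J|=|HxH|\le|G|$, doing this for $m$ vectors and all $\nu$ double cosets is covered by the first term of the bound.

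\smallskip
\noindent{\bf Step 2.} Step 1 has computed an isomorphism of $(H,H)$-bimodules
\[
\C G\longrightarrow\bigoplus_{\sigma,\tau}V_\sigma\otimes V_\tau^*\otimes\C^{n_{\sigma\tau}} .
\]
Choose a basis of each irreducible $G$-module in which its restriction to $H$ is a direct sum of the $V_\sigma$, and let $F$ be the resulting Fourier transform. After a permutation of coordinates, $F$ is a second bimodule isomorphism with the same source and target. By Schur's lemma, the two differ by a map
\[
\bigoplus_{\sigma,\tau}\id_{V_\sigma\otimes V_\tau^*}\otimes M_{\sigma\tau},
\]
where $M_{\sigma\tau}$ has size $n_{\sigma\tau}$.

We have $n_{\sigma\tau}=\langle\sigma^G,\tau^G\rangle$. Since $\langle\sigma^G,\sigma^G\rangle$ is the multiplicity of $\sigma$ in a module of dimension $I\sigma(1)$, it is at most $I$. The Cauchy--Schwarz inequality gives $n_{\sigma\tau}\le I$. Moreover $\sum n_{\sigma\tau}\sigma(1)\tau(1)=|G|$ and $\sum n_{\sigma\tau}^2=E(G,H)$. Lemma \ref{lem:block} now gives the second term of the bound.
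\end{proof}

\section{Simple groups}\label{sec:simple}

In this section $S$ is a nonabelian simple group and $N=|S|$.

\subsection{The cost of the standard maps}

\begin{proposition}\label{prop:standard}
For every standard map $\Phi$ of $S$ and every $m\ge1$,
\[
L(\Phi\otimes\id_m)\lesssim\beta(S)^\delta\,|S|\,\big(m+\beta(S)^{k-1}\big).
\]
\end{proposition}
\begin{proof}
Denote the right side by $Z$. Each $\C^\gamma S$ is a quotient of $\C\wS$, in such a way that a lift of $s\in S$ maps to a multiple of $u_s$. So $\Phi$ is a submatrix of a skew Fourier transform of $\wS$, multiplied by a diagonal matrix. It suffices to prove that $T(\wS,m)\lesssim Z$, and we may ignore finitely many groups $S$.

For a subgroup $K\le\wS$, put $m_K=m|\wS:K|$. We have $b(K)\le b(\wS)\lesssim\beta(S)$. By \eqref{eq:dense}, multiplying $m_K$ transformed elements of $\C K$ by one fixed element costs $\lesssim Z$. In particular, the choice of skew Fourier transform affects the cost of $m_K$ copies only by an additive term $\lesssim Z$.

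Let $S=A_n$. Let $K'<K$ be the preimages in $\wS$ of $A_{j-1}<A_j$, where $3\le j\le n$. Write $f\in\C K$ as $\sum_{i=1}^jg_if_i$, with coset representatives $g_i$ and $f_i\in\C K'$. In bases adapted to $K'$, the matrices $\rho(f_i)$ are obtained by copying blocks from the Fourier transform of $f_i$ on $K'$. Since $\rho(f)=\sum_i\rho(g_i)\rho(f_i)$, we get
\[
T(K,m_K)-T(K',m_{K'})\lesssim nZ .
\]
The preimage of $A_2$ has bounded order. Summing over $j$ and using $n^2\approx1$ proves the claim.

Let $S$ be of Lie type. We apply Proposition \ref{prop:double} to $\wS$ and a Borel subgroup $H$. Every $J\le H$ is solvable, so $T(J,m_J)\lesssim Z$ by Theorem \ref{thm:layers}. By (F1), $\nu\approx1$ and $I\approx q^u=\beta(S)$. By Lemma \ref{lem:E} and (F2),
\[
E(\wS,H)\le h(\wS)I^2\lesssim q^{r+2u}\approx|S| .
\]
So both terms in Proposition \ref{prop:double} are $\lesssim Z$.
\end{proof}

\subsection{Subgroups of intermediate index}
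Proposition \ref{prop:standard} is most effective when $m$ is large. If one simple group accounts for most of the order of $G$, its standard maps occur only a few times. The next lemma supplies a subgroup to use in that case.

\begin{lemma}\label{lem:subgroup}
For all but finitely many $S$, there is a subgroup $P^+\le\Aut(S)$ with $P^+S=\Aut(S)$ such that $P=P^+\cap S$ and $I=|S:P|$ satisfy
\[
I\ge|S|^{1/6},\qquad|P\backslash S/P|\approx1,\qquad I^{1/3}E(S,P)\lesssim|S| .
\]
In particular $I\lesssim|S|^{3/7}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:E}, we have $I^2\le E(S,P)\le h(S)I^2$. The lower bound shows that the last assertion follows from the others.

Let $S=A_n$ with $n$ large, and put $l=\lfloor n^{1/4}\rfloor$. Let $P^+<S_n$ be a Young subgroup with $l$ parts, as equal as possible. Then $l^n/(n+1)^l\le I\le l^n$, so $I\approx|S|^{1/4}$. A double coset of $P^+$ in $S_n$ is determined by an $l\times l$ matrix with entries in $\{0,\dots,n\}$. So $|P\backslash S/P|\le4(n+1)^{l^2}\approx1$. Finally $I^{1/3}E(S,P)\le h(S)I^{7/3}\lesssim|S|^{7/12}$.

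Let $S$ be of Lie type. We choose a set of simple roots that is invariant under all symmetries of the Coxeter diagram. It defines a parabolic subgroup $P$ of $S$. Automorphisms of $S$ are products of inner, diagonal, field and graph automorphisms, so they preserve the conjugacy class of $P$. Hence $P^+=N_{\Aut(S)}(P)$ satisfies $P^+S=\Aut(S)$ and $P^+\cap S=P$. By (F1), the condition on double cosets holds and $I\approx q^i$.

If the rank $r$ is at least $3$, we make the following choices. They apply to twisted and untwisted groups alike.
\[
\begin{array}{c|c|c|c}
\text{root system}&\text{Levi type}&i&D\\\hline
A_{2s-1}\ (s\ge2)&A_{s-1}\times A_{s-1}&s^2&4s^2-1\\
A_{2s}\ (s\ge2)&A_{s-1}\times A_{s-1}&s^2+2s&4s^2+4s\\
B_r,\ C_r\ (r\ge3)&A_{r-1}&r(r+1)/2&2r^2+r\\
D_4&A_1\times A_1\times A_1&9&28\\
D_r\ (r\ge5)&A_{r-2}&(r-1)(r+2)/2&2r^2-r\\
F_4&B_2&20&52\\
E_6&A_5&21&78\\
E_7&E_6&27&133\\
E_8&E_7&57&248
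\end{array}
\]
In every row $i\ge D/5$ and $7i/3+r\le D$. The first inequality gives $I\ge|S|^{1/6}$ when $|S|$ is large. The second, with (F2), gives $I^{1/3}E(S,P)\lesssim q^{7i/3+r}\lesssim|S|$.

For the root systems $A_1,A_2,B_2,G_2$ we take a Borel subgroup. Then $(i,D)$ is $(1,3)$, $(3,8)$, $(4,10)$ or $(6,14)$, so $D/3\le i\le3D/7$. It remains to show that $E(S,P)\lesssim I^2$. For $g\ne1$ we have $\pi(g)=O(I/q)$. This follows from (F4), except in type $A_1$, where $\pi(g)\le2$ and $I=q+1$. Since $h(S)\lesssim q^2$, Lemma \ref{lem:E} gives the required bound.
\end{proof}

\section{General case}\label{sec:general}

\subsection{A bound in terms of simple sections}

\begin{theorem}\label{thm:sections}
Every finite group $G$ has a Fourier transform $F$ such that, for all $m\ge1$,
\[
L(F\otimes\id_m)\lesssim m|G|+\max_S\ \beta(S)^\delta\Big(m|G|+\beta(S)^{k-1}|S|\Big),
\]
where $S$ runs over the simple sections of $G$. The maximum is zero if there are none.
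\end{theorem}
\begin{proof}
Take $F$ from Theorem \ref{thm:layers}. Since there are $O(\log2|G|)$ layers, it suffices to prove the bound for $m$ copies of one layer. The part that does not consist of standard maps costs $\lesssim m|G|$.

The number of divisors of $|G|$ is $\approx1$. By Sec.~\ref{subsec:facts}, the number of isomorphism types of simple sections is therefore $\approx1$, and each type has $\approx1$ standard maps. A given standard map of $S$ occurs at most $m|G|/|S|$ times. We evaluate all its occurrences together by Proposition \ref{prop:standard}, and sum over the standard maps.
\end{proof}

\subsection{Convolution}

\begin{theorem}\label{thm:conv}
For every finite group $G$, with $N=|G|$, we have
\[
\frac12\sum_\chi\chi(1)^\omega\le\mu(G)\lesssim\sum_\chi\chi(1)^\omega .
\]
\end{theorem}
\begin{proof}
Multiplication in $\C G$ is isomorphic, as a bilinear map, to a direct sum of matrix multiplications of sizes $\chi(1)$. By Sch\"onhage's asymptotic sum inequality \cite{schoenhage}, its rank is at least $\sum_\chi\chi(1)^\omega$. The rank of a bilinear map is at most twice the number of multiplications in any circuit that computes it \cite[Ch.~14]{bcs}. This proves the lower bound.

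For the upper bound take $k=1$, so that $\delta=\omega-2$. The ratio $|G|/h(G)$ does not increase on passing to a subgroup or a quotient \cite{gallagher}. By \eqref{eq:beta}, every simple section $S$ therefore satisfies $\beta(S)^2\lesssim|G|/h(G)$. Theorem \ref{thm:sections} with $m=1$ gives
\[
L(F)\lesssim|G|\Big(\frac{|G|}{h(G)}\Big)^{(\omega-2)/2}
=h(G)\Big(\frac1{h(G)}\sum_\chi\chi(1)^2\Big)^{\omega/2}\le\sum_\chi\chi(1)^\omega ,
\]
where the last step is Jensen's inequality. By \eqref{eq:inverse}, the same bound holds for $F^{-1}$. We compute $ff'=F^{-1}(F(f)F(f'))$. The matrix products in the middle also cost $\lesssim\sum_\chi\chi(1)^\omega$.
\end{proof}

\subsection{Fourier transforms}
From now on $k=4/3$, so that $\kappa=1+3\delta/7$.

\begin{corollary}\label{cor:small}
Let $K$ be a finite group, and let $m|K|\le N$.
\begin{enumerate}
\item If every simple section of $K$ has order at most $N^{6/7}$, then $K$ has a Fourier transform $F$ with $L(F\otimes\id_m)\lesssim N^\kappa$.
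\item If $|K|\le N^{6/7}$, then $T(K,m)\lesssim N^\kappa$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we have $\beta(S)\lesssim|S|^{1/2}\le N^{3/7}$. So the bound of Theorem \ref{thm:sections} is
\[
\lesssim N^{3\delta/7}\big(N+N^{1/7}N^{6/7}\big)=2N^\kappa .
\]
In (2) we also have $b(K)\le N^{3/7}$. The same computation then bounds the cost \eqref{eq:dense} of passing from $F$ to any skew Fourier transform.
\end{proof}

\begin{theorem}\label{thm:dft}
Every finite group $G$, with $N=|G|$, has a Fourier transform $F$ such that $L(F)\lesssim N^\kappa$ and $L(F^{-1})\lesssim N^\kappa$.
\end{theorem}
\begin{proof}
By \eqref{eq:inverse}, it suffices to bound $L(F)$. Every simple section of $G$ is a section of a composition factor. By Corollary \ref{cor:small}(1), we may thus assume that $G$ has a nonabelian composition factor $S$ with $|S|>N^{6/7}$. We may also assume that $N$ is large, so that Lemma \ref{lem:subgroup} applies to $S$. Let $P^+$, $P$ and $I$ be as in that lemma.

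Since $|S|^2>N$, the chief factor of $G$ that involves $S$ is $S$ itself. Conjugation on it gives a homomorphism $G\to\Aut(S)$ whose image contains $S$. Let $K$ be its kernel, and let $G_0$, $H$, $H_0$ be the preimages of $S$, $P^+$, $P$. From $P^+S=\Aut(S)$ we get $G=HG_0$. Also $H\cap G_0=H_0$. Hence
\[
|G:H|=I,\qquad|H\backslash G/H|\le|P\backslash S/P|\approx1 .
\]

We apply Proposition \ref{prop:double} to $H$, with $m=1$. Since $I\ge|S|^{1/6}>N^{1/7}$, every subgroup of $H$ has order at most $N^{6/7}$. By Corollary \ref{cor:small}(2), the first term of the bound is $\lesssim N^\kappa$.

For the second term we estimate $E(G,H)$. As a module over $H_0\times H_0$, the space $\C G$ is the direct sum of the spaces $g\,\C G_0$, where $g$ runs over representatives of $H/H_0$. Each summand is $\C G_0$ twisted by an automorphism of $H_0\times H_0$, so its character has the same norm as that of $\C G_0$. There are at most $|\Out(S)|$ summands. The triangle inequality gives
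\[
E(G,H)\le\dim\End_{H_0\times H_0}(\C G)\le|\Out(S)|^2E(G_0,H_0).
\]
The permutation character of $G_0$ on $G_0/H_0$ is inflated from $S$, and at most $|K|$ classes of $G_0$ lie over each class of $S$. By Lemma \ref{lem:E}, $E(G_0,H_0)\le|K|E(S,P)$. Lemma \ref{lem:subgroup} now yields
\[
I^{1/3}E(G,H)\lesssim|K|\,I^{1/3}E(S,P)\lesssim|K||S|\le N,\qquad I\lesssim N^{3/7}.
\]
So the second term is $\lesssim N^{3\delta/7}\cdot N=N^\kappa$.
\end{proof}

\end{document}
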